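\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dbar}{\bar{\partial}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
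\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}

\title[A Milnor--Wood inequality with moduli]{Surface group representations and a Milnor--Wood inequality with moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Toledo invariant of a representation of a genus $g$ surface group in $\PU(p,q)$, $p\le q$, satisfies $|\tau|\le p(2g-2)$. We prove a sharp refinement which takes account of the variation of the complex structure. If the Levi form of the energy on Teichm\"uller space has nullity $r$ at some point, then
\[
|\tau|\le p\,\max\Bigl\{2g-2-r,\ \frac{4g-4}{r+2}\Bigr\}.
\]
This gives sharp bounds for the dimension of non-abelian Hodge loci, and for the Toledo invariant of a representation which extends over a family of curves. It also shows that, in every rank and genus, the mapping class group has no bounded orbit and no invariant probability measure on any component with $|\tau|\ge 4p/3$.
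\end{abstract}

\maketitle

\section{Introduction}

A representation of a surface group is a topological object, but each complex structure on the surface converts it into a Higgs bundle. Holding one complex structure fixed, Bradlow, Garc\'ia-Prada and Gothen \cite{BGG} used this to describe the space of representations in $\PU(p,q)$. It is a union of subspaces $\cR[a,b]$, each connected \cite{BGG,BGGH}, and $\cR[a,b]$ is non-empty exactly when its Toledo invariant satisfies the Milnor--Wood inequality. However, the Higgs bundle changes with the complex structure, and the mapping class group acts on each $\cR[a,b]$. We ask what the Toledo invariant says about these two kinds of variation. The answer is a refinement of the Milnor--Wood inequality in which the bound drops as the representation acquires moduli.

Fix a closed oriented surface $S$ of genus $g\ge2$ and integers $1\le p\le q$. For a point $X$ of the Teichm\"uller space $\cT$ of $S$, a representation $\rho\in\cR[a,b]$ determines a polystable Higgs bundle
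\[
E=V\oplus W,\qquad \Phi=\begin{pmatrix}0&\beta\\ \gamma&0\end{pmatrix}
\]
on $X$, where $V$ and $W$ have ranks $p,q$ and degrees $a,b$. The Toledo invariant is $\tau=2(qa-pb)/(p+q)$, and the inequality of Domic and Toledo \cite{DT} reads $|\tau|\le p(2g-2)$.

Our tool is the energy $\cE_\rho(X)=\|\Phi\|^2$. As a function of $\rho$ it is the Morse function of \cite{BGG}. As a function of $X$ it is plurisubharmonic, by a theorem of Toledo \cite{Tol}. We write $r(\rho,X)$ for the dimension of the null space of its Levi form at $X$, and call it the \emph{nullity}. It bounds the number of directions in which $X$ can move while $\rho$ remains a variation of Hodge structure.

The null space was described in terms of $\Phi$ by To\v si\'c \cite{Tos}. Collier, Toulisse and Wentworth \cite{CTW} stratified the joint moduli space of curves and Higgs bundles by the nullity. They showed that it vanishes on the Cayley components, and asked which strata a given representation can meet. At the other extreme, Landesman and Litt \cite{LL1} proved that a variation of Hodge structure of rank less than $2\sqrt{g+1}$ which persists on a general curve is unitary. They also proved that a representation of rank less than $\sqrt{g+1}$ with finite mapping class group orbit has finite image \cite{LL2}. Their bound on consecutive Harder--Narasimhan slopes of a general isomonodromic deformation is the closest antecedent of our method. The results below have no restriction on the rank and cover every value of the nullity.

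To state them, put
\[
\tau_M(r)=
\begin{cases}
p\,(2g-2-r), & 0\le r\le 2g-4,\\[4pt]
(2g-2)\min\Bigl\{\dfrac{2p}{r+2},\ \dfrac{2pq}{(p+q)(r+1)}\Bigr\}, & 2g-3\le r\le 3g-3.
\end{cases}
\]
This function is strictly decreasing, and $\tau_M(0)$ is the Milnor--Wood bound.

\begin{theoremA}[Theorems \ref{thm:bound} and \ref{thm:sharp}]
For every $\rho\in\cR[a,b]$ and every $X\in\cT$,
\[
|\tau(a,b)|\le\tau_M\bigl(r(\rho,X)\bigr).
\]
The inequality is sharp on every Riemann surface $X$, in the following sense.
\begin{enumerate}
\item If $r\le 2g-4$, nullity $r$ occurs on every component with $|\tau|=\tau_M(r)$.
\item If $r\ge 2g-3$ and $q=p(r+1)$, there is a representation with nullity $r$ and $|\tau|=\tau_M(r)$.
\item If $p=q$ and $p\le|\tau|\le\tau_M(0)$, the largest nullity on $\cR[a,b]$ is exactly $\lfloor 2g-2-|\tau|/p\rfloor$.
\end{enumerate}
\end{theoremA}

For example, when $g\ge3$ the energy is strictly plurisubharmonic on all of $\cT$ as soon as $|\tau|>p(2g-3)$. The rigidity theorem \cite[Theorem B]{BGG} has the following extension, in which a branch divisor appears.

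\begin{theoremB}[Theorem \ref{thm:rigid}]
Suppose that $r=r(\rho,X)\le 2g-5$ and $\tau=\tau_M(r)$. Then $(E,\Phi)$ is the direct sum of a $\U(p,p)$-Higgs bundle and a polystable vector bundle of rank $q-p$. On the first summand $\det\gamma$ has divisor $p\Delta$, where $\Delta$ is effective of degree $r$. The null space of the Levi form consists of the Schiffer variations along $\Delta$.
\end{theoremB}

The \emph{Hodge locus} of $\rho$ is the set of $X\in\cT$ on which $\rho$ underlies a complex variation of Hodge structure. Such loci were introduced by Simpson \cite{Si2}; see \cite{HSYZ} for recent work.

\begin{theoremC}[Theorem \ref{thm:hodge}]
If the Hodge locus of $\rho$ contains a complex submanifold of dimension $r$, then $|\tau|\le\tau_M(r)$. In particular, if $|\tau|\ge 2p$ then
\[
r\le 2g-2-|\tau|/p .
\]
Equality is attained on every component for which $|\tau|/p$ is an integer at least $2$.
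\end{theoremC}

By a \emph{family} we mean a smooth projective family of genus $g$ curves over a connected smooth quasi-projective base. Its \emph{variation} is the dimension of its image in the moduli space of curves.

\begin{theoremD}[Theorem \ref{thm:family} and Corollary \ref{cor:mod}]
Suppose that the monodromy group of a family of variation $r$ preserves a probability measure on $\cR[a,b]$, or a non-empty compact subset. Then $|\tau(a,b)|\le\tau_M(r)$. In particular, the mapping class group can have a finite orbit, a bounded orbit or an invariant probability measure on $\cR[a,b]$ only if
\[
|\tau(a,b)|\le\tau_M(3g-3)<\tfrac43\,p .
\]
When $p=q$ this bound is $p\,\frac{2g-2}{3g-2}$. For every $g$, and suitable $p=q$, there are finite orbits with $\tau=p\,\frac{g-1}{2g-1}$.
\end{theoremD}

Thus the last bound is independent of the genus and has the right order of magnitude. One consequence is an Arakelov inequality for very general curves: the Hodge bundle of an abelian scheme of relative dimension $N$ has degree less than $N/3$, in place of the classical bound $N(g-1)$.

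The paper is organized as follows. Section \ref{sec:rep} recalls the known formula for the Levi form. In Section \ref{sec:higgs} we show that $r$ null directions extend $\Phi$ to a commuting Higgs field on a bundle $T$ of rank $r+1$, and we bound the slopes of $T$. Commuting Higgs fields also underlie the higher-dimensional inequalities of Viehweg and Zuo \cite{VZ} and of Koziarz and Maubon \cite{KM}.

The main step is in Section \ref{sec:bounds}. The proof of the Milnor--Wood inequality in \cite{BGG} applies stability to the kernel and image of $\gamma$. We replace these by the Harder--Narasimhan filtration of the extended $\gamma$, regarded as a Kronecker module over the function field of $X$. Commutativity makes this filtration invariant under $\beta$, and semi-invariants bound the degrees of its graded pieces. Section \ref{sec:examples} contains the examples, and Section \ref{sec:main} assembles the results.

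We do not determine the best constant for the full mapping class group; the two constants in Theorem D differ by a factor of at most $3/2$. Nor do we treat punctured surfaces or the exceptional Hermitian groups.

\section{Representations of surface groups}\label{sec:rep}

\subsection{Moduli spaces and invariants}

We recall some standard facts from \cite{Co,Hi,Si1} and \cite[\S\S2--3]{BGG}. Points of $\cR[a,b]$ are conjugacy classes of semisimple representations $\pi_1S\to\PU(p,q)$. Each lifts to a $\U(p,q)$-bundle $(E,D)$ with central curvature. A Hermitian metric $h$ on $E$ gives a decomposition $D=\nabla+\Psi$, with $\nabla$ unitary and $\Psi$ Hermitian. For an $\End E$-valued form $\alpha=\alpha_1dz+\alpha_2d\bar z$ on $X$ put
\[
\|\alpha\|^2=\int_X\tr(\alpha_1\alpha_1^*+\alpha_2\alpha_2^*)\,dx\,dy .
\]
The functional $\frac12\|\Psi\|^2$ attains its minimum $\cE_\rho(X)$ at a harmonic metric, which can be chosen compatible with the $\U(p,q)$-structure. Then $\Psi=\Phi+\Phi^*$, and $(E=V\oplus W,\Phi)$ is a polystable $\U(p,q)$-Higgs bundle. Every polystable $\U(p,q)$-Higgs bundle arises in this way.

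Write $\mu=\deg/\rk$. A $\Phi$-invariant subbundle $E'$ satisfies $\mu(E')\le\mu(E)$. If equality holds, its orthogonal complement is also holomorphic and invariant. The Toledo invariant is
\begin{equation}\label{eq:tau}
\tau=2\bigl(\deg V-p\,\mu(E)\bigr)=\frac{2pq}{p+q}\bigl(\mu(V)-\mu(W)\bigr).
\end{equation}
Passing to the dual Higgs bundle changes the sign of $\tau$ and preserves $\cE_\rho$. We may therefore assume $\tau\ge0$ whenever convenient.

On $\Omega^0(\End E)$ put $D''=\dbar+[\Phi,\cdot\,]$ and $D'=\partial_\nabla+[\Phi^*,\cdot\,]$. The K\"ahler identities give $(D'')^*D''=(D')^*D'$. It follows that $\ker D''$ is closed under adjoints, and that $\langle D''u,D''v\rangle$ is real when $u$ and $v$ are Hermitian.

\subsection{The Levi form of the energy}

The next proposition is known \cite{Tol,Tos,KWZ,CTW}. We include a short derivation.

\begin{proposition}\label{prop:levi}
The function $\cE=\cE_\rho$ is smooth on $\cT$. Let $\nu$ be a Beltrami differential on $X$, and let $X_t$ have $(1,0)$-forms spanned by $dz+t\nu\,d\bar z$. Write $\nu\Phi=\eta+D''\xi$ with $\eta$ orthogonal to the image of $D''$. Then at $t=0$
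\[
\partial_t\cE=-\int_X\nu\tr\Phi^2,\qquad
\partial_t\partial_{\bar t}\cE=2\|\eta\|^2,\qquad
|\partial_t\cE|^2\le\|\eta\|^2\,\cE .
\]
\end{proposition}

\begin{proof}
The bundle $(E,D)$ is an orthogonal sum of irreducible ones. On each summand the harmonic metric is unique up to a constant, and the kernel of the Jacobi operator consists of constants. By the implicit function theorem the metric can be chosen to depend smoothly on the complex structure.

Let $s$ be Hermitian. Changing the metric by $e^s$ amounts to replacing $D$ by $e^{s/2}De^{-s/2}$. This replaces $\Psi$ by
\[
\Psi_s=\Psi-\tfrac12\nabla s+\tfrac18[s,[s,\Psi]]+O(s^3).
\]
If $\Psi_s=\varphi_s\,dz+\varphi_s^*\,d\bar z$, the energy of this metric on $X_t$ is
\[
\int_X\frac{(1+|t\nu|^2)\tr(\varphi_s\varphi_s^*)-2\re(t\nu\tr\varphi_s^2)}{1-|t\nu|^2}\,dx\,dy .
\]
To second order in $(t,s)$ this equals
\[
\cE(X)-2\re\Bigl(t\!\int\nu\tr\Phi^2\Bigr)+2|t|^2\|\nu\Phi\|^2+2\re\langle t\nu\Phi,D''s\rangle+\tfrac14\|D''s\|^2 .
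\]
This gives the first formula.

Write $t\xi=s_1+is_2$ with $s_1,s_2$ Hermitian. The last two terms become $2\langle D''s_1,D''s\rangle+\frac14\|D''s\|^2$, whose minimum over $s$ is $-4\|D''s_1\|^2$. Averaging the resulting quadratic form over $t=1$ and $t=i$ gives
\[
\partial_t\partial_{\bar t}\cE=2\|\nu\Phi\|^2-2\|D''\xi\|^2=2\|\eta\|^2 .
\]
Finally, $\langle D''\xi,\Phi^*\rangle=0$ because $\Phi$ is holomorphic. Hence $\partial_t\cE=-\langle\nu\Phi,\Phi^*\rangle=-\langle\eta,\Phi^*\rangle$, and the Cauchy--Schwarz inequality applies.
\end{proof}

\begin{definition}
Let $\cK(\rho,X)\subset H^1(X,T_X)$ be the space of classes $[\nu]$ for which the equations
\begin{equation}\label{eq:xi}
\dbar\xi=\nu\Phi,\qquad[\Phi,\xi]=0
\end{equation}
have a solution $\xi\in\Omega^0(\End E)$. Put $r(\rho,X)=\dim\cK(\rho,X)$.
\end{definition}

\begin{corollary}\label{cor:F}
The null space of the Levi form of $\cE_\rho$ at $X$ is $\cK(\rho,X)$. The bounded function $F_\rho=-1/(1+\cE_\rho)$ is plurisubharmonic, and the null space of its Levi form is contained in $\cK(\rho,X)$.
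\end{corollary}

\begin{proof}
Equations \eqref{eq:xi} say that $\nu\Phi=D''\xi$, which proves the first statement. The proposition also gives $\partial_t\partial_{\bar t}F_\rho\ge(1+\cE_\rho)^{-3}\partial_t\partial_{\bar t}\cE_\rho$.
\end{proof}

\section{Higgs bundles and commuting Higgs fields}\label{sec:higgs}

A subspace $\cK\subset H^1(X,T_X)$ of dimension $r$ determines an extension
\begin{equation}\label{eq:T}
0\longrightarrow T_X\longrightarrow T\longrightarrow\cK\otimes\cO\longrightarrow0
\end{equation}
whose connecting map $\cK\to H^1(X,T_X)$ is the inclusion. It is the restriction to $X$ of the tangent bundle of a deformation of $X$ in the directions $\cK$. We regard $\Phi$ as a map $T_X\to\End E$.

\subsection{Extending the Higgs field}

\begin{proposition}\label{prop:extend}
Let $\cK=\cK(\rho,X)$. Then $\Phi$ extends to a holomorphic map $\Theta\colon T\to\End E$ of the form
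\[
\Theta_u=\begin{pmatrix}0&\beta_u\\ \gamma_u&0\end{pmatrix},
\qquad\text{with}\quad[\Theta_u,\Theta_v]=0\quad\text{for all }u,v .
\]
\end{proposition}

\begin{proof}
Let $\nu_1,\dots,\nu_r$ represent a basis of $\cK$. The space $\mathcal A=\ker D''$ is a finite-dimensional algebra closed under adjoints, so it is spanned by its unitary elements. Let $\xi_i$ be the unique solution of \eqref{eq:xi} for $\nu_i$ which is $L^2$-orthogonal to $\mathcal A$.

By uniqueness, $\xi_i$ is fixed under conjugation by unitary elements of $\mathcal A$, so it commutes with $\mathcal A$. Uniqueness also gives $\xi_i=-J\xi_iJ$, where $J=\mathrm{diag}(1_V,-1_W)$. Thus $\xi_i$ is off-diagonal.

Let $C=[\xi_i,\xi_j]$. It commutes with $\Phi$, and $\dbar C=[\nu_i\Phi,\xi_j]+[\xi_i,\nu_j\Phi]=0$. Hence $C$ and $C^*$ lie in $\mathcal A$. Then $\tr(CC^*)=\tr(\xi_i[\xi_j,C^*])=0$, so $C=0$.

As a smooth bundle, $T=T_X\oplus\bigoplus\C\epsilon_i$, with $\dbar\epsilon_i=\nu_i$. Setting $\Theta_{\epsilon_i}=\xi_i$ defines the required extension, which is holomorphic by \eqref{eq:xi}.
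\end{proof}

\begin{remark}\label{rem:converse}
Conversely, suppose that $T_X$ is a subsheaf of a vector bundle $T'$. Suppose that $\Phi$ extends to a holomorphic map $\Theta\colon T'\to\End E$ whose values commute with $\Phi$. Then $\cK(\rho,X)$ contains the image of $H^0(T'/T_X)\to H^1(T_X)$. Indeed, lift a section of $T'/T_X$ to a smooth section $\epsilon$ of $T'$ with $\nu=\dbar\epsilon\in\Omega^{0,1}(T_X)$, and take $\xi=\Theta_\epsilon$.

For $T'=T_X(\Delta)$, with $\Delta$ effective, this image is the space of \emph{Schiffer variations} along $\Delta$. It has dimension $\deg\Delta$ when $\deg\Delta\le 2g-3$.
\end{remark}

\subsection{The slopes of the extension}

Let $\cK$ be any subspace of dimension $r$. Let $\lambda_0\ge\dots\ge\lambda_r$ be the Harder--Narasimhan slopes of $T^*$, repeated according to rank. Their sum is $2g-2$. Put
\[
c=2g-3-r .
\]

\begin{lemma}\label{lem:slopes}
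\begin{enumerate}
\item If $c\ge0$, then $\sum_i\max\{\lambda_i-1,0\}\le c$.
\item If $c\le0$, then $T$ is semistable, so $\lambda_i=(2g-2)/(r+1)$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that a quotient bundle $Q$ of $T$ of rank $s$ and negative degree satisfies
\begin{equation}\label{eq:quot}
-\deg Q\le s+c .
\end{equation}
The map $T_X\to Q$ is non-zero, since otherwise $Q$ would be globally generated. Its cokernel $G$ is a quotient of $\cK\otimes\cO$, of rank $s-1$ and degree $\deg Q+2g-2$. The composition $\cK\to H^0(G)\to H^1(T_X)$ is the inclusion, so $r\le h^0(G)$.

Since $G$ is globally generated, it contains $\cO^{s-1}$ with cokernel of length $\deg G$. Therefore
\[
r\le h^0(G)\le s-1+\deg Q+2g-2,
\]
which is \eqref{eq:quot}.

For (1), apply \eqref{eq:quot} to the dual of the step of the Harder--Narasimhan filtration of $T^*$ containing the slopes greater than $1$, if there are any. For (2), apply it to the dual of the maximal destabilizing subbundle, of rank $s$ say. This gives
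\[
\lambda_0\le1+\frac cs\le1+\frac c{r+1}=\frac{2g-2}{r+1}=\mu(T^*).\qedhere
\]
\end{proof}

\section{Bounds on the topological invariants}\label{sec:bounds}

\subsection{Kronecker modules}

Let $k=\C(X)$, and denote generic fibres by a subscript $k$. A \emph{Kronecker module} is a pair $(A,B)$ of finite-dimensional $k$-vector spaces with linear maps $\gamma_u\colon A\to B$ depending linearly on $u\in T_k$. Its slope is
\[
\sigma=\frac{\dim A}{\dim A+\dim B},
\]
and it is \emph{semistable} if no non-zero submodule has larger slope. Every Kronecker module has a unique Harder--Narasimhan filtration, with semistable quotients of strictly decreasing slopes. This filtration is preserved by all endomorphisms. By uniqueness and Galois descent, semistability is preserved on passing to the algebraic closure $\bar k$.

We use King's criterion \cite{King} in the following form. Suppose that $(A,B)$ is semistable, with dimensions $p',q'>0$. Then there are an integer $N\ge1$ and a polynomial $f$ over $\bar k$, on the space of all module structures on $(A,B)$, such that $f(\gamma)\ne0$ and
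\begin{equation}\label{eq:king}
f(g_B\,\cdot\,g_A^{-1})=(\det g_B)^{Np'}(\det g_A)^{-Nq'}f(\,\cdot\,)
\end{equation}
for all $g_A\in\mathrm{GL}(A)$ and $g_B\in\mathrm{GL}(B)$.

Choose a basis $e_0,\dots,e_r$ of $T_k$ adapted to the Harder--Narasimhan filtration of the vector bundle $T$, so that $e_i$ has slope $-\lambda_i$. Write $\gamma_i=\gamma_{e_i}$.

\begin{lemma}\label{lem:kron}
Let $V'$ and $W'$ be vector bundles of ranks $p',q'>0$. Let $\gamma\colon V'\otimes T\to W'$ be a holomorphic map whose generic fibre is a semistable Kronecker module. Then there are numbers $w_i$ with
\[
\sum_iw_i=1,\qquad 0\le w_i\le\frac{\rk\gamma_i}{\max\{p',q'\}},\qquad
\mu(V')-\mu(W')\le\sum_iw_i\lambda_i .
\]
\end{lemma}

\begin{proof}
Choose bases $\{x\}$ of $V'_k$ and $\{y\}$ of $W'_k$ adapted to the Harder--Narasimhan filtrations of the two bundles. Let $\mu(x)$ and $\mu(y)$ be the corresponding slopes, so that $\deg V'=\sum\mu(x)$ and $\deg W'=\sum\mu(y)$. Tensor products of semistable bundles are semistable, and holomorphic maps respect the filtrations by slope. Hence the matrix entries of $\gamma_i$ satisfy
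\begin{equation}\label{eq:entry}
\gamma_i^{yx}\ne0\quad\Longrightarrow\quad\mu(x)-\mu(y)\le\lambda_i .
\end{equation}

Take $f$ as in \eqref{eq:king}. Applying \eqref{eq:king} to diagonal matrices shows that every monomial of $f$ is a product of $Np'q'$ entries, in which each $x$ occurs $Nq'$ times and each $y$ occurs $Np'$ times.

The polynomial $P(t_0,\dots,t_r)=f(t_0\gamma_0,\dots,t_r\gamma_r)$ is non-zero. We bound its degree in $t_i$. Let $g_B$ act by $t_i$ on the image of $\gamma_i$ and by $1$ on a complement. Then $g_B^{-1}t_i\gamma_i=\gamma_i$, while $g_B^{-1}\gamma_l$ is polynomial in $t_i^{-1}$ for $l\neq i$. By \eqref{eq:king}, the degree of $P$ in $t_i$ is at most $Np'\rk\gamma_i$. Scaling a complement of $\ker\gamma_i$ instead shows that it is also at most $Nq'\rk\gamma_i$.

Let $\prod t_i^{n_i}$ be a monomial occurring in $P$, and put $w_i=n_i/(Np'q')$. The first two assertions follow. Some monomial of $f$ with exactly $n_i$ factors from $\gamma_i$, for each $i$, is non-zero at $\gamma$. Adding the inequalities \eqref{eq:entry} over its factors gives
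\[
Nq'\deg V'-Np'\deg W'\le\sum_in_i\lambda_i ,
\]
which is the third assertion.
\end{proof}

\subsection{The canonical filtration}

Now take $\cK=\cK(\rho,X)$ and $\Theta$ as in Proposition \ref{prop:extend}. The maps $\gamma_u$ make $(V_k,W_k)$ a Kronecker module. Its Harder--Narasimhan filtration is the generic fibre of a filtration by subbundles
\[
0=E_0\subset E_1\subset\dots\subset E_\ell=E,\qquad E_j=V_j\oplus W_j .
\]
Let $V_j'=V_j/V_{j-1}$ and $W_j'=W_j/W_{j-1}$ have ranks $p_j$ and $q_j$. The slopes $\sigma_j=p_j/(p_j+q_j)$ are strictly decreasing.

\begin{lemma}\label{lem:invariant}
Each $E_j$ is $\Phi$-invariant.
\end{lemma}

\begin{proof}
We work over $k$. Invariance under the maps $\gamma_u$ holds by construction. We may assume $j<\ell$, so that $\sigma_j>0$. Then $E_j$ has no non-zero quotient module of slope $0$, and hence $W_j=\sum_v\gamma_v(V_j)$.

The product $\Theta_u\Theta_v$ preserves $V$ and $W$ and commutes with every $\Theta_w$. It is therefore an endomorphism of the Kronecker module, and so it preserves the filtration. This gives
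\[
\beta_u(W_j)=\sum_v\beta_u\gamma_v(V_j)\subset V_j .
\]
Thus $E_j$ is invariant under $\Theta$, and in particular under $\Phi$.
\end{proof}

Put $\tau_j=\dfrac{2p_jq_j}{p_j+q_j}\bigl(\mu(V_j')-\mu(W_j')\bigr)$, with $\tau_j=0$ if $p_jq_j=0$.

\begin{proposition}\label{prop:sum}
We have $\tau\le\sum_j\tau_j$, with equality only if $\mu(E_j)=\mu(E)$ for all $j\ge1$.
\end{proposition}

\begin{proof}
Let $\delta_j=\deg E_j-\mu(E)\rk E_j$. Then $\delta_0=\delta_\ell=0$, and $\delta_j\le0$ by Lemma \ref{lem:invariant} and semistability. A direct calculation gives
\[
\deg V_j'-p_j\,\mu(E)=\sigma_j(\delta_j-\delta_{j-1})+\tfrac12\tau_j .
\]
Summing over $j$ and using \eqref{eq:tau}, we obtain
\[
\tau=\sum_j\tau_j+2\sum_{j<\ell}(\sigma_j-\sigma_{j+1})\,\delta_j ,
\]
and each coefficient $\sigma_j-\sigma_{j+1}$ is positive.
\end{proof}

\subsection{The inequality}

\begin{theorem}\label{thm:bound}
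For all $\rho\in\cR[a,b]$ and $X\in\cT$ we have $|\tau|\le\tau_M(r(\rho,X))$.
\end{theorem}

\begin{proof}
We may assume $\tau\ge0$. Put $m_j=\min\{p_j,q_j\}$ and $M_j=\max\{p_j,q_j\}$, so that $\sum m_j\le p$. Apply Lemma \ref{lem:kron} to each graded piece with $m_j>0$. The weights it provides satisfy $w_i\le m_j/M_j$.

\emph{The case $r\le2g-4$.} Here $c\ge1$. Lemma \ref{lem:slopes}(1) gives $\sum w_i\lambda_i\le1+c\,m_j/M_j$. Hence
\begin{equation}\label{eq:piece}
\tau_j\le\frac{2m_j(M_j+c\,m_j)}{M_j+m_j}
=m_j\Bigl(c+1-(c-1)\frac{M_j-m_j}{M_j+m_j}\Bigr)\le m_j(c+1).
\end{equation}
By Proposition \ref{prop:sum}, $\tau\le p(c+1)=p(2g-2-r)$.

\emph{The case $r\ge2g-3$.} Lemma \ref{lem:slopes}(2) gives
\[
\tau_j\le\frac{2p_jq_j}{p_j+q_j}\cdot\frac{2g-2}{r+1}.
\]
The function $xy/(x+y)$ is concave and homogeneous of degree one, so $\sum p_jq_j/(p_j+q_j)\le pq/(p+q)$. This yields one of the two bounds. For the other, note that the $r+1$ weights sum to $1$, so $M_j\le(r+1)m_j$ whenever $m_j>0$. Therefore $p_jq_j/(p_j+q_j)\le m_j(r+1)/(r+2)$, and summing gives $\tau\le2p(2g-2)/(r+2)$.
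\end{proof}

\subsection{Rigidity and extreme values of the Toledo invariant}

\begin{theorem}\label{thm:rigid}
Suppose that $r=r(\rho,X)\le2g-5$ and $\tau=p(2g-2-r)$. Then
\[
(E,\Phi)=(V\oplus W_1,\Phi)\oplus(W'',0),
\]
where $\rk W_1=p$ and $W''$ is polystable. There is an effective divisor $\Delta$ of degree $r$ such that the determinant of $\gamma\colon V\to W_1\otimes K_X$ has divisor $p\Delta$, and $\cK(\rho,X)$ is the space of Schiffer variations along $\Delta$.
\end{theorem}

\begin{proof}
Every inequality in the first case of the preceding proof is an equality, and now $c\ge2$. From $\sum m_j=p=\sum p_j$ we get $p_j\le q_j$ for all $j$. From \eqref{eq:piece} we then get $p_j=q_j$ whenever $p_j>0$. The slopes $\sigma_j$ are distinct, so $E_1=V\oplus W_1$ with $\rk W_1=p$.

Proposition \ref{prop:sum} gives $\mu(E_1)=\mu(E)$, so $E_1$ splits off. Its orthogonal complement $W''$ lies in $W$. Hence $W''$ has zero Higgs field and is polystable.

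We now have $\mu(V)-\mu(W_1)=c+1$. By Lemma \ref{lem:slopes}(1), $\lambda_i\le c+1$ for all $i$, with equality for at most one index. Lemma \ref{lem:kron} therefore forces $\lambda_0=c+1$, $w_0=1$ and $\rk\gamma_0=p$. So the last Harder--Narasimhan quotient of $T$ is a line bundle $Q$ of degree $-(2g-2-r)$.

As in the proof of \eqref{eq:quot}, the map $T_X\to Q$ is non-zero. Thus $Q=T_X(\Delta)$ with $\Delta$ effective of degree $r$, and $\cK$ injects into $H^0(Q/T_X)$. Both spaces have dimension $r$, which identifies $\cK$.

Finally, $u\mapsto\det\gamma_u$ defines a non-zero map $\Sym^pT\to L$, where $L=\det W_1\otimes\det V^*$ has degree $-p(c+1)$. The last Harder--Narasimhan quotient of $\Sym^pT$ is $Q^p$, which has the same degree, and all the other slopes are larger. The map therefore factors through an isomorphism $Q^p\to L$. Its restriction to $T_X^p$ has divisor $p\Delta$.
\end{proof}

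\section{Extremal examples}\label{sec:examples}

\subsection{Branched hyperbolic structures}

Moving the branch points of a branched hyperbolic structure is a classical way to deform the conformal structure while keeping the holonomy fixed.

\begin{proposition}\label{prop:branched}
Let $0\le r\le2g-3$ and $\tau(a,b)=p(2g-2-r)$. For every $X\in\cT$ there is a $\rho\in\cR[a,b]$ whose Hodge locus contains a complex submanifold of dimension $r$ through $X$.
\end{proposition}

\begin{proof}
Let $\Delta$ be a reduced divisor of degree $r$. Let $H$ be the $\U(1,1)$-Higgs bundle $\cO\oplus T_X(\Delta)$ with $\beta=0$ and $\gamma$ the canonical section of $\cO(\Delta)$. It is stable, because $\deg T_X(\Delta)<0$. It corresponds to a representation $\rho_0$ in $\PU(1,1)$ and an equivariant holomorphic map from $\widetilde X$ to the disc, simply ramified along $\Delta$.

Near each point of $\Delta$ write this map as $z\mapsto z^2$. Remove a small disc and reglue by $w^2+t_i=z^2$. This gives a holomorphic family $X_t$, for small $t\in\C^r$, in which every member has a $\rho_0$-equivariant holomorphic map to the disc. The Kodaira--Spencer classes are the Schiffer variations along $\Delta$, so the family is immersed in $\cT$ near $t=0$.

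Let $U$ be polystable of rank $p$ and degree $a$. Then $U\otimes H$ has degrees $(a,a-\tau)$ and slope $(a+b)/(p+q)$. If $q>p$, add a polystable bundle $U'$ of rank $q-p$ and degree $b-a+\tau$, which has the same slope. The result defines a point $\rho\in\cR[a,b]$. Since $U$ and $U'$ correspond to projectively unitary representations, $\rho$ is a variation of Hodge structure on every $X_t$.
\end{proof}

\begin{proposition}\label{prop:etale}
Let $p=q$, $0\le r\le2g-3$ and $0<\tau(a,b)\le p(2g-2-r)$. For every $X$ there is a $\rho\in\cR[a,b]$ with $r(\rho,X)\ge r$.
\end{proposition}

\begin{proof}
Here $\tau=a-b$. Let $\pi\colon X'\to X$ be a connected \'etale cover of degree $p$. Choose effective divisors $\Delta$ on $X$ of degree $r$, and $\Delta'$ on $X'$ of degree $p(2g-2-r)-\tau$. Let $L_1$ be a line bundle of degree $a$ on $X'$. Then $L_2=L_1\otimes T_{X'}(\pi^*\Delta+\Delta')$ has degree $b$.

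With $\beta=0$ and $\gamma$ the canonical section, $L_1\oplus L_2$ is a stable Higgs bundle. Its direct image carries a harmonic metric, so it is a polystable $\U(p,p)$-Higgs bundle with degrees $(a,b)$. The Higgs field vanishes on $\Delta$, and Remark \ref{rem:converse} applies with $T'=T_X(\Delta)$.
\end{proof}

\subsection{The tangent bundle of a deformation}

\begin{proposition}\label{prop:tangent}
Let $\cK\subset H^1(X,T_X)$ be any subspace of dimension $r\ge2g-3$, and let $T$ be the extension \eqref{eq:T}. Take $V=\cO$, $W=T$, $\beta=0$, and let $\gamma$ be given by the inclusion $T_X\to T$. This $\U(1,r+1)$-Higgs bundle is stable, has $\tau=2(2g-2)/(r+2)$, and has nullity at least $r$.
\end{proposition}

\begin{proof}
We have $\mu(E)=-(2g-2)/(r+2)$, which gives the value of $\tau$. A subbundle of $T$ has slope at most $\mu(T)<\mu(E)$, by Lemma \ref{lem:slopes}(2).

Any other proper invariant subbundle compatible with the splitting is $\cO\oplus W'$ with $T_X\subset W'\ne T$. The quotient $T/W'$ is globally generated, so $\deg W'\le-(2g-2)$. Hence $\mu(\cO\oplus W')<\mu(E)$.

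The identity map of $T$ extends $\gamma$ and gives a commuting extension of $\Phi$. Remark \ref{rem:converse} now applies with $T'=T$.
\end{proof}

\subsection{Finite orbits}

We use the construction of Atiyah and Kodaira \cite{At,Ko}.

\begin{proposition}\label{prop:AK}
For every $g\ge2$ there are an integer $N$ and a semisimple representation $\pi_1S\to\U(N,N)$ with finite mapping class group orbit and $\tau=N(g-1)/(2g-1)$.
\end{proposition}

\begin{proof}
Let $X_1\to X$ be a connected \'etale double cover with involution $\iota$. Let $\pi\colon X_2\to X_1$ be the cover with group $H_1(X_1,\Z/2)$. Put $d=\deg(X_2\to X)$ and $\delta=d(2g-2)$.

Let $Z\subset X_2\times X_1$ be the union of the graphs of $\pi$ and $\iota\pi$, which are disjoint. The map $\pi^*$ vanishes on $H^1(X_1,\Z/2)$, so all three K\"unneth components of the class of $Z$ are even. Hence $\cO(Z)=L^2$ for some line bundle $L$.

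The corresponding double cover is a smooth family of curves over $X_2$. The anti-invariant part of its first cohomology is a polarized real variation of Hodge structure of weight one. Its Hodge bundle is $\mathrm{pr}_{1*}(\omega\otimes L)$, where $\omega=\mathrm{pr}_2^*K_{X_1}$, and has rank $2g-1$. Since $\omega\cdot\omega=0$, $L\cdot\omega=\delta$ and $L\cdot L=-\delta/2$, the Grothendieck--Riemann--Roch formula gives it degree
\[
\tfrac12L\cdot(L+\omega)=\delta/4 .
\]
The direct image on $X$ is a polarized variation of Hodge structure, hence semisimple. It has $N=d(2g-1)$ and $\tau=\delta/2=d(g-1)$.

The mapping classes in a subgroup of finite index lift to $X_1$ and $X_2$. The lifts act on the pair $(X_2\times X_1,Z)$ and permute its finitely many branched double covers. So the orbit is finite.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Nullity and Hodge loci}

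\begin{theorem}\label{thm:hodge}
Let $\rho\in\cR[a,b]$. If $\cE_\rho$ is constant on a complex submanifold $Z\subset\cT$ of dimension $r$, then $|\tau|\le\tau_M(r)$. This applies to every connected complex submanifold of the Hodge locus, and more generally of the locus where the harmonic map is conformal. For $r\le2g-4$, every component with $|\tau|=\tau_M(r)$ contains a representation whose Hodge locus contains such a submanifold.
\end{theorem}

\begin{proof}
The Levi form of $\cE_\rho$ vanishes along $Z$. By Corollary \ref{cor:F}, $r(\rho,X)\ge r$ for $X\in Z$. Theorem \ref{thm:bound} and the monotonicity of $\tau_M$ give the inequality.

On the Hodge locus $\Phi$ is nilpotent, so $\tr\Phi^2=0$, which is the condition of conformality. Wherever $\tr\Phi^2=0$ we have $d\cE_\rho=0$, by Proposition \ref{prop:levi}. The last statement is Proposition \ref{prop:branched}.
\end{proof}

Since $\tau_M(r)<2p$ for $r\ge2g-3$, this proves Theorem C.

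\begin{theorem}\label{thm:sharp}
Statements $(1)$--$(3)$ of Theorem A hold.
\end{theorem}

\begin{proof}
We may assume $\tau>0$. For (1) use Proposition \ref{prop:branched}. For (2) take the direct sum of $p$ copies of the Higgs bundle in Proposition \ref{prop:tangent}. In both cases $\tau=\tau_M(r)$ and the nullity is at least $r$. It equals $r$ because $\tau_M$ is strictly decreasing.

For (3), note that when $p=q$ we have $\tau_M(r)=p(2g-2-r)$ for $r\le2g-3$, and $\tau_M(r)<p$ for larger $r$. Theorem \ref{thm:bound} therefore gives the upper bound, and Proposition \ref{prop:etale} attains it.
\end{proof}

\subsection{Families of curves}

We pass from invariance to the vanishing of a Levi form by a standard use of the maximum principle.

\begin{theorem}\label{thm:family}
Let $\mathcal C\to Y$ be a family of variation $r$. If its monodromy group preserves a Borel probability measure on $\cR[a,b]$, or a non-empty compact subset, then $|\tau(a,b)|\le\tau_M(r)$.
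\end{theorem}

\begin{proof}
Let $\kappa\colon\widetilde Y\to\cT$ be the equivariant holomorphic classifying map, and choose $y_0$ where $d\kappa$ has rank $r$. The function $F_\rho(X)$ of Corollary \ref{cor:F} is invariant under the diagonal action of the mapping class group. It is continuous in $\rho$, by the non-abelian Hodge homeomorphism. It is equicontinuous in $X$, because a quasiconformal map changes the energy by at most its dilatation.

Suppose first that $m$ is an invariant probability measure. Then
\[
u(y)=\int F_\rho(\kappa(y))\,dm(\rho)
\]
descends to a bounded continuous plurisubharmonic function on $Y$. Such a function extends to a smooth compactification of $Y$, so it is constant.

Choose $r$ closed holomorphic discs centred at $y_0$ whose tangent vectors have independent images under $d\kappa$. On each disc, the boundary average of $F_\rho\circ\kappa$ minus its central value is non-negative, and its integral against $m$ is zero. So there is a $\rho$ for which $F_\rho\circ\kappa$ is harmonic on all $r$ discs. Corollary \ref{cor:F} gives $r(\rho,\kappa(y_0))\ge r$.

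Suppose next that $C$ is an invariant compact set. Then $u(y)=\max_{\rho\in C}F_\rho(\kappa(y))$ is constant, for the same reason. Choose $\rho$ attaining the maximum at $y_0$. The plurisubharmonic function $F_\rho\circ\kappa$ then has a maximum at $y_0$, so it is constant. Again $r(\rho,\kappa(y_0))\ge r$.

In both cases Theorem \ref{thm:bound} finishes the proof.
\end{proof}

\begin{corollary}\label{cor:total}
Let $\mathcal C\to Y$ be a family of variation $r$, and let $\pi_1\mathcal C\to\PU(p,q)$ be any representation. Then its restriction to a fibre satisfies $|\tau|\le\tau_M(r)$. Equality can occur for all $p\le q$ and all even $r$ with $2\le r\le2g-6$.
\end{corollary}

\begin{proof}
The semisimplification of the restriction has the same Toledo invariant and is fixed by the monodromy group. This proves the inequality.

For equality, fix a curve $X_0$ of genus two, and put $d=g-1-r/2\ge2$. Take a Hurwitz family of connected degree $d$ covers of $X_0$ with $r$ simple branch points. Its fibres have genus $g$. Its variation is $r$, because its Kodaira--Spencer classes are the Schiffer variations at the ramification points.

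Pull back a Fuchsian representation $\pi_1X_0\to\mathrm{SU}(1,1)$ to the total space. The sum of $p$ copies and a trivial representation of rank $q-p$ has $|\tau|=2pd=p(2g-2-r)$.
\end{proof}

\begin{corollary}\label{cor:mod}
If a subgroup of finite index in the mapping class group has a relatively compact orbit or an invariant probability measure on $\cR[a,b]$, then
\[
|\tau(a,b)|\le\tau_M(3g-3)\le p\,\frac{4g-4}{3g-1}<\frac43\,p .
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:family} to the universal curve over a suitable finite cover of the moduli space of curves.
\end{proof}

Together with Proposition \ref{prop:AK}, this proves Theorem D. By \cite[\S6]{BGG}, the number of non-empty spaces $\cR[a,b]$ is $2p(p+q)(g-1)+\gcd(p,q)$. The same count shows that at most $\frac43p(p+q)+\gcd(p,q)$ of them can contain a bounded orbit, whatever the genus.

\begin{corollary}
The Hodge bundle of an abelian scheme of relative dimension $N$ over a very general curve of genus $g$ has degree at most $N(g-1)/(3g-2)$.
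\end{corollary}

\begin{proof}
The abelian scheme spreads out over a family of variation $3g-3$. Its monodromy lies in $\mathrm{Sp}(2N,\mathbb R)\subset\U(N,N)$, and $|\tau|$ is twice the degree of the Hodge bundle. Apply Corollary \ref{cor:total}.
\end{proof}

\begin{remark}
Corollary \ref{cor:mod} cannot be obtained from the Gromov norm of the fibre class. The mapping class group of the once-punctured surface acts on the circle, and this action has Euler number $\pm(2g-2)$ on the subgroup $\pi_1S$. So the Milnor--Wood bound is attained by a circle action which extends over the universal curve. Representations in $\PU(p,q)$ which extend in this way fall short of it by a factor of at least $(3g-1)/2$.
\end{remark}

\end{document}
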